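\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\nn}{\mathfrak n}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{\textbf{The sharp growth rate of slow dynamos over closed Riemannian surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Garcia de Andrade [arXiv (2009)] argued from particular fields that dynamo action in two-dimensional geometries of negative curvature is slow. Soward [J Fluid Mech (1987)] found, by formal asymptotics, that one flat cellular flow amplifies magnetic field at the rate $\ln\ln R/\ln R$, where $R$ is the magnetic Reynolds number. Here this is proved to be the generic law for steady three-component flows with a stream function over a closed surface of negative curvature. The largest growth rate is $\lambda(\ln\ln R+O(\ln\ln\ln R))/\ln R$, where $\lambda$ is the largest saddle exponent. The upper bound holds for every metric and every Morse stream function. The matching growing mode exists under an explicit condition on the helicity along the separatrices. A proof of Soward's formula for the Roberts flow is a special case.
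\end{abstract}

\section{Introduction}

Garcia de Andrade \cite{GA} studied an induction equation with a diffusive Ricci term in hyperbolic and anti-de Sitter geometries. For force-free fields, with the advection term neglected, he obtained a rate $\gamma(\eta)$ that vanishes with the diffusivity $\eta=1/R$, and concluded that the dynamo is slow. That rate is negative for small $\eta$, so the questions of whether any field grows, and how fast, were left open. The fast dynamo of Chicone and Latushkin \cite{CL} does not answer them, because it is a chaotic flow on the unit tangent bundle of the surface.

Smooth steady fast dynamos are now known on the flat torus as well, by the work of Coti Zelati, Sorella and Villringer \cite{CSV}. Less has been proved about slow ones. Vishik \cite{V} and Klapper and Young \cite{KY} exclude fast action for smooth flows without, respectively, exponential stretching or topological entropy. Their theorems concern the limit $\eta\to0$ and give no rate. Some regularity is needed, since Niebel \cite{N} has built a Lipschitz fast dynamo depending on two coordinates only. Navarro-Fern\'andez and Villringer \cite{NV} proved that smooth helical flows have modes growing at a rate of order $R^{-1/3}$.

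The closest earlier work is that of Soward \cite{S}. Using the boundary layers of Childress \cite{Ch}, he formally derived the much larger rate $\ln\ln R/\ln R$ for the cellular flow of Roberts \cite{R}, at wavenumbers near $(R/\ln R)^{1/2}$. Courvoisier, Gilbert and Ponty \cite{CGP} identified similar modes in cat's-eye flows. We know of no earlier proof of an upper or a lower bound of this order, even for the Roberts flow.

Both bounds are proved here, with the same leading constant, for generic flows over curved surfaces. The picture of thin magnetic sheets, the scale of the wavenumber and the reduction to a heat equation along a separatrix come from \cite{Ch,S}. The matrix condition that locates the eigenvalues resembles the quantization rules for homoclinic resonances in \cite{BFRZ}. The proof rests on an exact equation for the axial electric field and on the maximum principle.

Section 2 gives the equations and the theorem. Section 3 shows that growing fields concentrate on separatrices. Section 4 proves the upper bound and Section 5 the lower bound. Section 6 applies them to negative curvature and to the flat torus, and Section 7 concludes.

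\section{The induction equation over a Riemannian surface}

Let $\Sigma$ be a closed connected oriented smooth Riemannian surface with Gauss curvature $K$. Give $\Sigma\times S^1$ the product metric, with axial coordinate $z$ modulo $2\pi$ and $Z=\partial_z$. Let $\psi,w\in C^\infty(\Sigma)$, where $\psi$ is a Morse function with at least one saddle. Define $u$ by $i_u\,dA=d\psi$, and put $v=u+wZ$. The induction equation is
\begin{equation}\label{ind}
\partial_tB=\curl(v\times B)-\eta\curl\curl B,\qquad \dv B=0 .
\end{equation}
Its diffusion term equals $\eta(\nabla^2B-\mathrm{Ric}\,B)$. Let $\gamma(\eta)$ be the largest real part of an eigenvalue of (\ref{ind}).

By the Morse lemma and a rescaling, each saddle $s$ has local coordinates in which
\begin{equation}\label{morse}
\psi-\psi(s)=xy,\qquad u=\Lambda(x,y)(x\partial_x-y\partial_y),\qquad \Lambda(s)=|\nabla y|^2(s)=\lambda_s>0 .
\end{equation}
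Here $\lambda_s^2=-\det\mathrm{Hess}\,\psi(s)$. Put $\lambda=\max_s\lambda_s$ and $S_*=\{s:\lambda_s=\lambda\}$.

A separatrix $e:s\to s'$ is an orbit of $u$ from $s$ to $s'$, where $s=s'$ is allowed. Let $\ve_e^-$ be the sign of $x$ as it leaves $s$, and $\ve_e^+$ the sign of $y$ as it reaches $s'$. Suppose that $w$ has a single value $w_*$ on $S_*$. For separatrices with both ends in $S_*$, define the circulation, axial drift and helicity
\begin{equation}
\Gamma_e=\int_e|u|^2dt,\qquad z_e=\int_e(w-w_*)\,dt,\qquad H_e=\int_e(v-w_*Z)\cdot\curl v\,dt .
\end{equation}
The last integrand equals $\nabla\psi\cdot\nabla w-(w-w_*)\Delta\psi$. All three integrands are $O(|u|)$, so the integrals converge. Define a matrix indexed by $S_*$ by
\begin{equation}
M(k)_{s's}=\sum_{e:s\to s'}\ve_e^+\ve_e^-\,H_e\,\Gamma_e^{-1/2}\,e^{-ikz_e}.
\end{equation}

\begin{theorem}
For each such flow there is a constant $C$ such that, for all sufficiently large $R=1/\eta$,
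\begin{equation}\label{upper}
\gamma(\eta)\le\lambda\,\frac{\ln\ln R+C\ln\ln\ln R}{\ln R}.
\end{equation}
If $w$ is constant on $S_*$ and $M(k)$ is not nilpotent for some integer $k$, then also
\begin{equation}\label{lower}
\gamma(\eta)\ge\lambda\,\frac{\ln\ln R-C\ln\ln\ln R}{\ln R}.
\end{equation}
\end{theorem}

\paragraph{Mode equations.} It is enough to consider fields $B=(b+qZ)e^{ikz+ht}$, with $b$ tangent to $\Sigma$ and $k\ge0$ an integer. We allow a divergence-free force $F=(F_H+F_zZ)e^{ikz+ht}$ on the right of (\ref{ind}), and suppress the exponential. With the scalar operator
\[
\cS=h+\eta k^2+ikw+u\cdot\nabla-\eta\Delta ,
\]
the equations are
\begin{equation}\label{modes}
(h+\eta k^2+ikw)b+[u,b]-\eta(\nabla^2-K)b=F_H,\qquad \cS q=b\cdot\nabla w+F_z .
\end{equation}
For any one-form $\alpha$, the first equation gives
\begin{equation}\label{form}
\cS(\alpha(b))=(L_u\alpha)(b)+\alpha(F_H)+O\big(\eta|\nabla\alpha||\nabla b|+\eta(|\alpha|+|\nabla^2\alpha|)|b|\big).
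\end{equation}
Where $u\ne0$ we write
\begin{equation}\label{split}
b=au+p\,\frac{\nabla\psi}{|u|^2},\qquad a=\frac{b\cdot u}{|u|^2},\qquad p=d\psi(b).
\end{equation}

Put $\mathbf E=v\times B-\eta\curl B$. Its axial component is $E=p-\eta\curl b$. From $\partial_tB=\curl\mathbf E+F$ we get
\[
\partial_t\mathbf E=v\times\curl\mathbf E-\eta\curl\curl\mathbf E+v\times F-\eta\curl F .
\]
Since $Z$ is parallel, the axial component of the first two terms on the right is $(-v\cdot\nabla+\eta\Delta_{\Sigma\times S^1})E+\partial_z(v\cdot\mathbf E-\eta\dv\mathbf E)$. Moreover $v\cdot\mathbf E=-\eta v\cdot\curl B$ and $\dv\mathbf E=B\cdot\curl v-v\cdot\curl B$. Hence
\begin{equation}\label{E}
\cS E=-ik\eta\,B\cdot\curl v+d\psi(F_H)-\eta\curl F_H .
\end{equation}
For $k=0$ and $F=0$ the source vanishes. This is the cancellation behind Zeldovich's anti-dynamo theorem \cite{Z}.

\paragraph{Scales.} Throughout, $\eta$ is small and
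\[
\delta=\sqrt\eta,\qquad \beta=k\delta,\qquad T=\ln(1/\delta),\qquad \ell=(\ln T)^2,\qquad \rho=e^{-\ell}.
\]
Thus $\delta$ is smaller than every power of $\rho$, and $\rho$ is smaller than every power of $1/T$. Positive constants $c,C$ are independent of $\eta,k,h$ and may change from line to line. The symbol $\nn$ stands for any quantity that is $O(\rho^c)$, and we call such quantities \emph{negligible}. Both $T^C\nn$ and $\sqrt\nn$ are negligible.

We shall assume, for a chosen number $\mu$, that
\begin{equation}\label{stand}
\|b\|_\infty\le1,\quad \beta\le C,\quad 0<\re h\le C,\quad \mu\le\re h+\beta^2,\quad \mu\asymp\frac{\ln T}{T}.
\end{equation}
Put $\cA=\mu+u\cdot\nabla-\eta\Delta$.

\begin{lemma}\label{comp}
Let $\kappa$ be real, $f$ complex and $W$ positive, all smooth on the closure of a domain. If $(\cA+\kappa)W>|(\cS+\kappa)f|$ in the domain and $W\ge|f|$ on its boundary, then $W\ge|f|$ throughout. The same holds if an imaginary potential is added to $\cS$.
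\end{lemma}

\begin{proof}
Where $f\neq0$, Kato's inequality gives $(\cA+\kappa)|f|\le|(\cS+\kappa)f|$. At an interior maximum $m>1$ of $|f|/W$ we would have $(\cA+\kappa)(|f|-mW)\ge0$, a contradiction.
\end{proof}

We call $W$ a \emph{barrier}. Some parts of the boundary can be ignored. Suppose that $W_0\ge\delta^C$, $(\cA+\kappa)W_0\ge cW_0/T$ and $\delta|\nabla W_0|\le CTW_0$. When $\kappa\ge0$ we take $W_0=1$. If
\[
u\cdot\nabla\chi\ge0,\qquad \delta|\nabla\chi|+\eta|\Delta\chi|\le CT^{-3},
\]
then the product rule gives $(\cA+\kappa)(W_0e^\chi)>0$. To estimate $f=O(\delta^{-C})$ at a point $X$, add $\delta^{10}W_0e^{\chi-\chi(X)}$ to the barrier. This term dominates $|f|$ wherever $\chi\ge\chi(X)+T^2$. We call such boundary points \emph{remote}, and absorb the cost $\delta^{10}W_0$ into other errors. The following are remote:
\begin{itemize}
\item points with $|\psi-\psi(X)|\ge\delta T^5$, by $\chi=\pm\psi/(\delta T^3)$;
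\item in a domain within $C\rho$ of a saddle, points with $|\psi-\psi(X)|\ge\delta\rho T^5$, by $\chi=\pm\psi/(\delta\rho T^3)$;
\item near a saddle, points with $x^2\ge x(X)^2+\rho^2$, by $\chi=x^2/\sqrt\delta$.
\end{itemize}

\section{Concentration of the field on separatrices}

This section gives rough bounds, in which powers of $T$ may be lost. Consider the components of level sets of $\psi$ that contain a critical point. For small fixed $d_0$, they have disjoint neighbourhoods on which $\psi$ differs from the critical value by less than $d_0$. Let $d$ be the modulus of this difference there, and let $d=d_0$ elsewhere. The Morse property gives $|u|^2\ge cd$.

Let $L_j$ be the union of the components of $\{d<\delta/(j\rho)\}$ that contain a saddle. We assume that $F$ vanishes near the critical points, that $|\nabla^jF|\le C_j\delta^{1-j}$ for $j\ge0$, and that $|F|\le\delta\nn$ outside $L_4$.

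\begin{lemma}\label{crude}
Under these assumptions and (\ref{stand}):
\begin{enumerate}
\item[(a)] $|\nabla^jb|\le C_j\delta^{-j}$, $|p|\le C\delta T$ and $|q|+\delta|\nabla q|\le CT$.
\item[(b)] In a fixed neighbourhood of a saddle,
\[
|b^y|\le C(|y|+\delta T),\qquad |b^x|\le \frac{CT^5\delta}{|y|+\delta}.
\]
For $|x|,|y|\le2\rho$ one has $|b|+\delta|\nabla b|\le T^C\omega$, where $\omega=\rho^{1/2}+(\delta/(|y|+\delta))^{1/2}$.
\item[(c)] Outside $L_1$, the quantities $b$, $\delta\nabla b$, $p/\delta$ and $q$ are negligible. So is $a$ wherever $d\ge\delta/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The field $be^{ikz+ht}$ solves a closed parabolic system and is bounded for $t\le0$. Use coordinates centred on a moving fluid particle and dilated by $1/\delta$. In them the system is uniformly parabolic, and its coefficients and force are bounded with all their spatial derivatives. Interior estimates give the first bound. Interpolation with the second derivative then gives
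\begin{equation}\label{interp}
\delta|\nabla b(X)|\le C\Big(\sup_{\mathrm{dist}(\cdot,X)\le\delta}|b|\Big)^{1/2}.
\end{equation}
Since $L_ud\psi=0$, equations (\ref{modes}) and (\ref{form}) give
\begin{equation}\label{pq}
|\cS(p/\delta)|+|\cS q|\le C\big(|b|+\delta|\nabla b|+|F|/\delta\big).
\end{equation}
A constant barrier on $\Sigma$ bounds $p/\delta$ and $q$ by $CT$. The interior estimate then bounds $\nabla q$.

(b) The form $\alpha=u^\flat/|u|^2$ has $\alpha(u)=1$. Hence $L_u\alpha$ annihilates $u$, and it equals $O(|u|^{-2})d\psi$. By (\ref{form}),
\begin{equation}\label{a}
|\cS a|\le C\delta T|u|^{-2}\qquad\text{where }|u|\ge\delta .
\end{equation}
Apply a constant barrier on the component of $\{|\psi-\psi(X)|<\delta T^5\}$ through $X$, whose whole boundary is remote. This gives
\begin{equation}\label{afar}
|a|\le C\delta T^2/d\qquad\text{where }d\ge2\delta T^5 .
\end{equation}

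Near a saddle, $\alpha=dy/\Lambda$ satisfies $L_u\alpha=-\Lambda\alpha-(\partial_x\Lambda/\Lambda)d\psi$. Therefore
\begin{equation}\label{by}
(\cS+\Lambda)(b^y/\Lambda)=O(\delta T).
\end{equation}
On a fixed small square, use the barrier $C\sqrt{y^2+\eta}+C\delta T$. The outflow sides are remote from the middle half of the square, so the bound on $b^y$ follows there.

Next, $|xb^y|\le C\delta T^5$. For $|xy|\le2\delta T^5$ this follows from the bound just proved, and otherwise from (\ref{split}) and (\ref{afar}). The identity $yb^x=p-xb^y$, together with $|b|\le1$, now bounds $b^x$. The last claim of (b) follows from (\ref{interp}).

(c) Where $d\ge\delta/(4\rho)$, both $a$ and $b$ are negligible by (\ref{split}) and (\ref{afar}). At an extremum of $\psi$, Morse coordinates give $u=\Lambda(y\partial_x-x\partial_y)$ for some smooth $\Lambda$. In the disc $d\le\delta/(4\rho)$, equation (\ref{form}) shows that $(\cS\pm i\Lambda(0))(b^x\pm ib^y)$ is negligible. By Lemma \ref{comp}, $b$ is negligible in that disc, and hence everywhere outside $L_4$. By (\ref{interp}), $\delta\nabla b$ is negligible outside $L_2$. Finally apply constant barriers to (\ref{pq}), with remote boundaries as for (\ref{afar}).
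\end{proof}

\section{Magnetic sheets, flux tubes and the upper bound}

We now follow the field through a saddle and then along a separatrix. Near the level of a saddle $s$, put
\[
\xi=\frac{\psi-\psi(s)}\delta,\qquad m(\xi)=1+\frac1{|\xi|+\rho},\qquad g_\sigma(\xi)=\frac{e^{-\xi^2/2\sigma}}{\sqrt{2\pi\sigma}} .
\]
The \emph{box} of $s$ is $|x|,|y|\le\rho$, and its \emph{core} is the part where $|\xi|\le\rho^{1/2}$. Its two \emph{entries} are $|y|=\rho$, $|x|\le2\rho$. Its two \emph{exits} are $|x|=\rho$, $|\xi|\le1/\rho$. On an exit, $|y|=\delta|\xi|/\rho$ and $T^C\omega\le\nn m$.

Let $A$, $P$, $Q$ be the suprema of $|a|$, $|p|/\delta$, $|q|$ over all entries. By Lemma \ref{crude}, $A\le C$ and $P,Q\le CT$. Put
\[
\vt_s=\delta^{\mu/\lambda_s}\le\vt=\delta^{\mu/\lambda}.
\]

\paragraph{Passage through a saddle.} For $\re\alpha>-1$ define the entire functions
\[
G^\pm_\alpha(y)=\int_0^\infty r^\alpha g_\eta(y\mp r)\,dr,\qquad G_\alpha=G^+_\alpha+G_\alpha^- .
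\]
Integration by parts shows that they solve $\eta G''+yG'=\alpha G$. Suppose $\re\alpha\ge-1+1/T$, $|\alpha|\le2$ and $j\le2$. For real $y$ and $|\theta|\le\delta$,
\begin{equation}\label{G}
|\partial^jG^\pm_\alpha(y-i\theta)|\le CT(|y|+\delta)^{\re\alpha-j},\qquad G_\alpha(y)\ge c(|y|+\delta)^\alpha\quad(\alpha\text{ real}).
\end{equation}
The factor $T$ can be dropped when $\re\alpha\ge-1/2$. To check these bounds, scale to $\delta=1$ and split the integral smoothly near $r=(1+|y|)/4$. The inner part has Gaussian decay in $y$, with a factor $1/(1+\re\alpha)$. In the outer part, move the derivatives onto $r^\alpha$.

Let $\nu_s=\mu/\lambda_s-1/T$. On $|x|,|y|\le2\rho$, (\ref{morse}) and (\ref{G}) give $(u\cdot\nabla-\eta\Delta)G_\alpha=(-\lambda_s\alpha+O(\rho T))G_\alpha$ for real $\alpha$. Hence
\begin{equation}\label{super}
(\cA+j\lambda_s)G_{\nu_s+j}\ge\frac cT\,G_{\nu_s+j}\quad(j=-1,0,1),\qquad \cA G_{-1/2}\ge cG_{-1/2}.
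\end{equation}
On the exits, $(|y|+\delta)^{\nu_s}\asymp\vt_s$. Also $\rho^{\nu_s}\to1$.

\begin{lemma}\label{box}
Put $\hat q=q-(w-w(s))a$. On the exits of $s$,
\[
|E|/\delta\le(C\vt_sP+\nn)m,\quad |\hat q|\le(C\vt_sQ+\nn)m,\quad |a|\le\big(C\vt_s(A+TP)+\nn\big)m .
\]
For $|\xi|\ge\rho^{1/2}$ the factor $T$ can be dropped. In the box, $b^y$ is negligible, $b^x$ is negligible outside the core, and $|b|\le C\vt_sTP+\nn$.
\end{lemma}

\begin{proof}
Work first on $|x|<2\rho$, $|y|<\rho$, where the sides $|x|=2\rho$ are remote. By (\ref{pq}) and Lemma \ref{crude}(b), a barrier for $p/\delta$ is
\[
CPG_{\nu_s}+T^C\big(\rho^{1/2}+\delta^{1/2}G_{-1/2}\big).
\]
The same function with $Q$ in place of $P$ is a barrier for $q$. On the exits, $|E-p|/\delta$ and $|\hat q-q|$ are at most $T^C\omega$. This proves the first two bounds.

For (\ref{by}), use the barrier $C(A+\nn)G_{\nu_s+1}+C\delta T$. On an exit, (\ref{split}) gives $|a|\le C|b^y/y|+C|p/(\delta\xi)|$. This proves the third bound, without $T$, for $|\xi|\ge\rho^{1/2}$.

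To treat the core, restrict the domain to $|\xi|<2\rho^{1/2}$. Its new sides are remote, with $W_0=G_{\nu_s-1}$. By (\ref{super}), any $f=O(\delta^{-C})$ on this domain satisfies the implication
\begin{equation}\label{core}
\left.\begin{array}{l}|f|\le X\delta/\rho\ \text{ on }|y|=\rho\\[2pt]
|(\cS-\lambda_s)f|\le X\delta G_{\nu_s-1}/T\end{array}\right\}
\ \Longrightarrow\ |f|\le C(X+\nn)\,\delta G_{\nu_s-1}\ \text{ in the core.}
\end{equation}
In this domain $|xb^y|\le C\delta\rho^{1/2}$. So (\ref{form}) and Lemma \ref{crude}(b) give
\begin{equation}\label{bx}
yb^x=p+O(\delta\rho^{1/2}),\qquad |(\cS-\lambda_s)b^x|\le C\rho|b^x|+C\delta\le\nn\,\delta G_{\nu_s-1}.
\end{equation}
Thus (\ref{core}) applies to $b^x$ with $X=P+\nn$. On the exits, $a=b^x/(\Lambda x)+\nn$, and (\ref{G}) gives the remaining bounds in the core. In the rest of the box $|y|\ge\delta\rho^{-1/2}$, so Lemma \ref{crude}(b) applies.
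\end{proof}

\paragraph{Passage along a separatrix.} The \emph{tube} of $e:s\to s'$ consists of the orbit segments with $|\xi|\le1/\rho$ running from the corresponding exit of $s$ to an entry of $s'$. The boxes and tubes cover $L_1$.

Let $\tau$ be the time measured from a fixed transversal to $e$. On the tube, $|\tau|\le C\ell$ and $|u|\ge c\rho$. By Gronwall's inequality, the derivatives of any fixed order of the coordinates $(\tau,\psi)$, and of their inverse, are $O(\rho^{-C})$. Let $\tau_-$ be the value of $\tau$ where $e$ leaves the box. On the whole exit, $\tau=\tau_-+O(\delta\rho^{-C})$. Integrating along $e$, put
\[
\sigma(\tau)=\rho^2+2\int_{\tau_-}^\tau|u|^2dt .
\]
Then $\sigma\ge c|u|^2$, and $\sigma=2\Gamma_e+\nn$ at the entry. Suppose that $U(\sigma,\xi)$ solves $U_\sigma=\frac12U_{\xi\xi}$, and that $U$ and its first two derivatives are $O(\rho^{-C})$. Since $|\nabla\psi|=|u|$, the chain rule gives
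\begin{equation}\label{heat}
(u\cdot\nabla-\eta\Delta)U=O(\delta\rho^{-C}).
\end{equation}

For comparisons we prolong the tube by one unit of time. The new end is remote, by $\chi=\tau/\sqrt\delta$. All differential inequalities below hold on the prolonged tube.

\begin{lemma}\label{tube}
Let $f=O(\rho^{-C})$ be negligible on $|\xi|=1/\rho$, and let $0\le X_1,X_2\le T^C$. Suppose that $|f|\le X_1g_{\rho^2}+X_2m$ on the exit and $|\cS f|\le X_2g_\sigma+\nn$ in the tube. Then
\[
|f|\le C(X_1+\ell X_2)\sigma^{-1/2}+\nn .
\]
\end{lemma}

\begin{proof}
Use (\ref{heat}) and the barrier
\[
\big(X_1+X_2(1+\tau-\tau_-)\big)g_\sigma+CX_2\Big(1+\int_\rho^1g_{\sigma+r^2}(\xi)\frac{dr}r\Big)+\nn .
\]
On the exit, for $|\xi|\le1/4$, the range $|\xi|+\rho\le r\le2(|\xi|+\rho)$ contributes at least $c/(|\xi|+\rho)$ to the integral. So the barrier dominates the data. The integral is everywhere at most $\ell\sigma^{-1/2}$.
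\end{proof}

Three scalars satisfy $\cS f\approx0$ on the tube. First, $\cS a=O(\delta\rho^{-C})$ by (\ref{a}). Next, $b=au+O(\delta\rho^{-C})$, and $\nabla a$ and $\nabla q$ are $O(\rho^{-C}/\delta)$. Hence (\ref{modes}) gives
\[
\cS\hat q=O(\delta\rho^{-C}),\qquad B=a(v-w(s)Z)+\hat qZ+O(\delta\rho^{-C}).
\]
Let $H(\tau)$ and $J(\tau)$ be the integrals of $(v-w(s)Z)\cdot\curl v$ and $Z\cdot\curl v$ along $e$ from $\tau_-$ to $\tau$. Both are $O(\ell)$. By (\ref{E}) and the product rule, the third scalar satisfies
\begin{equation}\label{Ehat}
\hat E=E/\delta+i\beta(Ha+J\hat q),\qquad \cS\hat E=d\psi(F_H)/\delta+O(\delta\rho^{-C}).
\end{equation}
On the exit, $\hat E=E/\delta+\nn$. On the entry, $E/\delta=p/\delta+\nn$.

Apply Lemmas \ref{box} and \ref{tube} to $a$, $\hat q$ and $\hat E$, and use Lemma \ref{crude}(c) outside $L_1$. We obtain
\begin{align}
A+\|b\|_\infty&\le C\ell\vt(A+TP)+\nn,\label{lA}\\
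Q&\le CA+C\ell\vt Q+\nn,\label{lQ}\\
P&\le C\ell\vt P+C\beta\ell(A+\ell\vt Q)+\nn\qquad(\text{if }F=0).\label{lP}
\end{align}

\begin{proof}[Proof of (\ref{upper})]
Suppose that, for arbitrarily small $\eta$, there is an unforced mode with
\[
\re h\ge\gamma_0:=\frac\lambda T\Big(\frac12\ln T+10\ln\ln T\Big).
\]
If $b=0$, then $\cS q=0$ and so $q=0$. We may therefore take $\|b\|_\infty=1$. The energy identity for $b$ gives $\re h+\beta^2\le\|\nabla u\|_\infty$.

If $\beta^2\le2\lambda\ln T/T$, take $\mu=\gamma_0$, so that $\vt=T^{-1/2}\ell^{-5}$. Otherwise take $\mu=2\lambda\ln T/T$, so that $\vt=T^{-2}$. In both cases (\ref{stand}) holds, $\ell\vt\to0$ and $\beta\ell^2\vt T\to0$.

Now (\ref{lQ}) and (\ref{lP}) give $P\le C\beta\ell A+\nn$. Then (\ref{lA}) makes $\|b\|_\infty$ negligible, which is a contradiction. Since $T=\frac12\ln R$, (\ref{upper}) follows.
\end{proof}

\section{Growing modes driven by separatrix helicity}

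In this section we prove (\ref{lower}). We show that the response to a suitable force is bounded on a small circle in the $h$-plane but large at its centre. This is possible only if the circle encloses an eigenvalue.

\paragraph{Parameters.} Subtracting $w_*$ from $w$ changes only the imaginary parts of eigenvalues, so let $w_*=0$. Rotations of a torus are uniformly recurrent. Hence, for some $c_0>0$, the positive integers $k$ for which $M(k)$ has spectral radius at least $c_0$ have bounded gaps. Choose such a $k=k(\eta)$ with
\[
\beta\sim T^{-1/2}\ell^{-5}.
\]
It suffices to prove (\ref{lower}), with a fixed $C$, along a subsequence of any sequence $\eta\to0$. We may thus assume that $M(k)\to M_\infty$, where $M_\infty$ has an eigenvalue $\zeta$ with $c_0\le|\zeta|\le C$. Put
\[
N(h)=\frac{-i\beta\,\delta^{h/\lambda}}{\sqrt{4\pi}\,h}.
\]
With $Y=h_0T/\lambda$, the equation $\zeta N(h_0)=1$ reads $Ye^Y=-i\zeta\beta T/(\sqrt{4\pi}\lambda)$. Its principal solution satisfies
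\begin{equation}\label{h0}
h_0=\frac\lambda T\Big(\frac12\ln T+O(\ln\ln T)\Big).
\end{equation}

Fix $r_0\in(0,1)$ such that $I-e^{-Y'}M_\infty/\zeta$ is invertible for all $|Y'|=r_0$. Let $\mathcal D$ be the closed disc $|h-h_0|\le r_0\lambda/T$. We have $\zeta N(h)=e^{-(h-h_0)T/\lambda}h_0/h$. So $I-N(h)M_\infty$ has a uniformly bounded inverse on $\partial\mathcal D$.

For $h\in\mathcal D$, take $\mu=\re h$. Then
\begin{equation}\label{sizes}
\beta T\vt\asymp\ln T,\qquad \vt\le T^{-1/3},\qquad \vt_s\le T^{-c}\vt\quad(s\notin S_*).
\end{equation}

It is enough to show that $\mathcal D$ contains an eigenvalue of the first equation in (\ref{modes}). Indeed, taking its divergence shows that $q=(i/k)\dv b$ solves the second equation when $F_z=(i/k)\dv F_H$, and this choice makes $\dv B=0$. Suppose, then, that $\mathcal D$ contains no eigenvalue.

\paragraph{Phases.} Near $s\in S_*$ put
\[
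\varphi_s=\int_0^x\frac{w(r,0)}{r\Lambda(r,0)}dr-\int_0^y\frac{w(0,r)}{r\Lambda(0,r)}dr .
\]
This function is smooth, and $w-u\cdot\nabla\varphi_s=O(|xy|)$. Let $e:s\to s'$ have both ends in $S_*$. Extend the function $\int_{-\infty}^\tau w\,dt$ from $e$ to a fixed smooth function $\varphi_e$ along $e$, equal to $\varphi_s$ near the start and to $\varphi_{s'}+z_e$ near the end. On the tube, $w-u\cdot\nabla\varphi_e=O(\delta|\xi|)$. For either phase,
\begin{equation}\label{conj}
\begin{split}
e^{ik\varphi}\cS e^{-ik\varphi}={}&h+u\cdot\nabla-\eta\Delta+2ik\eta\nabla\varphi\cdot\nabla\\
&+\beta^2(1+|\nabla\varphi|^2)+ik\eta\Delta\varphi+ik(w-u\cdot\nabla\varphi).
\end{split}
\end{equation}
Since $|h|\le\beta$, every $U$ as in (\ref{heat}) satisfies
\begin{equation}\label{res}
|\cS(e^{-ik\varphi_e}U)|\le C\beta\big((1+|\xi|)|U|+|u||U_\xi|\big)+\nn .
\end{equation}
Take $U=g_\sigma$, and treat $|\xi|\le\ell\sqrt\sigma$ and $|\xi|>\ell\sqrt\sigma$ separately. This gives
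\begin{equation}\label{beam}
|\cS(e^{-ik\varphi_e}g_\sigma)|\le C\beta\ell g_\sigma+\nn .
\end{equation}

\paragraph{The force.} Let $l$ be a left eigenvector of $M_\infty$ for $\zeta$. Since $lM_\infty\ne0$, some separatrix $e_0$ with both ends in $S_*$ ends at a saddle $s_0$ with $l_{s_0}\ne0$. Near $e_0$ put
\[
F_H=\Theta\,\beta\delta\,\chi_1'(\tau)\chi_0(\psi)\,e^{-ik\varphi_{e_0}}g_\sigma(\xi)\frac{\nabla\psi}{|u|^2},\qquad F_z=\frac ik\dv F_H .
\]
Here $\chi_1$ rises smoothly from $0$ to $1$ within $|\tau|\le1$, and $\chi_0$ is a fixed narrow cutoff equal to $1$ near $\psi(s_0)$. For $0\le\Theta\le1$ this force meets the assumptions of Section 3.

Let $b_h$ be the solution for $\Theta=1$. By ellipticity it exists and is holomorphic in $h$ on $\mathcal D$, with values in the continuous vector fields. For each $h$, choose $\Theta>0$ so that $b=\Theta b_h$ satisfies
\begin{equation}\label{norm}
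\max(\Theta,\|b\|_\infty)=1 .
\end{equation}
All estimates below are uniform on $\mathcal D$.

\paragraph{Step 1: the field arriving at a saddle.} By Lemma \ref{tube}, the force adds at most $C\beta\ell$ to (\ref{lP}). Since $A\le C$, we get $Q\le C$ and $P\le C\beta\ell$.

Apply Lemma \ref{tube} to $\hat q$ and $\hat E$. On $e_0$, first subtract $\Theta\beta\chi_1e^{-ik\varphi_{e_0}}g_\sigma$ from $\hat E$ and use (\ref{beam}). At the end of a tube with both ends in $S_*$, this gives
\begin{equation}\label{entry}
\frac p{\beta\delta}=-iH_ea+\mathbf 1_{e=e_0}\,\Theta e^{-ik\varphi_e}g_{2\Gamma_e}(\xi)+O(T^{-c}).
\end{equation}
Suppose instead that a tube starts at $s\notin S_*$. Then (\ref{sizes}) and Lemmas \ref{box} and \ref{tube} show that $b=O(T^{-c})$ in the box of $s$ and in the tube. They also give $a=O(T^{-c})$ and $p/\delta=O(\beta T^{-c})$ at its end.

\paragraph{Step 2: the arriving field is constant across the core.} Let $e$ have both ends in $S_*$. On $\tau=0$, the function $e^{ik\varphi_e}a$ has bounded $\xi$-derivatives of every order, by Lemma \ref{crude}(a). Multiply it by a fixed cutoff in $\psi$, and let $U$ be its heat evolution in $\sigma$. The derivatives of $U$ remain bounded.

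Compare $a-e^{-ik\varphi_e}U$ on $\tau>0$ with the barrier $C\beta(1+\tau)(1+\sigma+\xi^2)$, using (\ref{res}). For $|\xi|\le1$ the lateral sides are remote, so $|e^{ik\varphi_e}a-U|\le C\beta\ell$ there.

Combining this with Step 1, every separatrix $e$ ending at a saddle $s\in S_*$ has a number $P_e=O(\beta\ell)$ such that, on its entry,
\begin{equation}\label{Pe}
e^{ik\varphi_s}p/\delta=P_e+O(\beta T^{-c})\qquad(|\xi|\le2\rho^{1/2}).
\end{equation}

\paragraph{Step 3: the sheet leaving a saddle.} Fix $s\in S_*$, and write $P_\pm$ for $P_e$ on $y=\pm\rho$. Put $\nu=h/\lambda$ and $\theta=2k\eta\,(\nabla\varphi_s\cdot\nabla y)(s)/\lambda=O(\beta\delta)$. Define
\[
V=\delta e^{-ik\varphi_s}\big(P_+G^+_{\nu-1}(y-i\theta)-P_-G^-_{\nu-1}(y-i\theta)\big).
\]
Freeze the coefficients in the first line of (\ref{conj}) at $s$ and subtract $\lambda$. On functions of $y$ the result is $\lambda[\nu-1-(y-i\theta)\partial_y-\eta\partial_y^2]$, which annihilates $e^{ik\varphi_s}V$.

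The second line of (\ref{conj}) is $O(\beta^2)$ in the domain of (\ref{core}). The defining integral gives $|G^\pm_{\nu-1}(y-i\theta)|\le CG_{\nu_s-1}(y)$, and (\ref{G}) controls the errors from freezing. Therefore
\[
|(\cS-\lambda)V|\le(C\beta^3\ell+\nn)\,\delta G_{\nu_s-1}.
\]
On $|y|=\rho$ we have $|b^x-V|\le C\beta T^{-c}\delta/\rho$, by (\ref{bx}), (\ref{Pe}) and $\rho^\nu=1+O(T^{-c})$. Since $\beta^2T\sim\ell^{-10}$, (\ref{core}) applies to $b^x-V$ with $X=C\beta\ell^{-9}$.

Splitting the defining integral at $r=\delta$ gives
\[
G^\pm_{\nu-1}(y-i\theta)=\frac{\delta^\nu}\nu g_\eta(y-i\theta)+O\big((|y|+\delta)^{\re\nu-1}\big).
\]
Also $g_\eta(y-i\theta)-g_\eta(y)=O(\beta/(|y|+\delta))$. Define the sheet amplitude
\begin{equation}\label{Phi}
\Phi_s=\frac{\delta^{h/\lambda}}h(P_+-P_-)=O(\ell).
\end{equation}
By (\ref{G}) and (\ref{sizes}), we conclude that in the core
\begin{equation}\label{sheet}
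e^{ik\varphi_s}b^x=\lambda\Phi_s\,\delta g_\eta(y)+O(\ell^{-8}).
\end{equation}
On the exits the error is $O(\ell^{-8})\delta/(|y|+\delta)$. Evaluating (\ref{sheet}) at $s$ shows that $|\Phi_s|\le C$.

On the exit of a separatrix $e$ leaving $s$, we have $x=\ve_e^-\rho$ and $\delta g_\eta(y)=\rho g_{\rho^2}(\xi)$. Hence
\begin{equation}\label{exit}
e^{ik\varphi_s}a=\ve_e^-\Phi_sg_{\rho^2}(\xi)+O(\ell^{-8})m(\xi).
\end{equation}
For $|\xi|\ge\rho^{1/2}$ this follows instead from Lemma \ref{box}, since the Gaussian is negligible there.

\paragraph{Step 4: closing the cycle.} By (\ref{exit}) and Lemma \ref{tube}, $|u||a|\le C|\Phi_s|+O(\ell^{-7})$ on tubes leaving $s\in S_*$. Together with (\ref{sheet}), Step 1 and Lemmas \ref{crude} and \ref{box}, this gives
\begin{equation}\label{control}
\|b\|_\infty\le C|\Phi|+o(1),\qquad \Phi=(\Phi_s)_{s\in S_*}.
\end{equation}

For $e:s\to s'$ with both ends in $S_*$, apply Lemma \ref{tube} to $a-\ve_e^-\Phi_se^{-ik\varphi_e}g_\sigma$, using (\ref{beam}) and (\ref{exit}). This difference is $O(\ell^{-7})$ at the entry. Evaluating (\ref{entry}) at $\xi=0$, we find
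\[
\frac{P_e}\beta=\frac{e^{-ikz_e}}{\sqrt{4\pi\Gamma_e}}\big(-iH_e\ve_e^-\Phi_s+\mathbf 1_{e=e_0}\Theta\big)+o(1).
\]
Substitution in (\ref{Phi}) yields
\begin{equation}\label{final}
\big(I-N(h)M_\infty\big)\Phi=\Theta N(h)\,\mathbf f+o(1).
\end{equation}
The only nonzero entry of $\mathbf f$ is at $s_0$, and it has modulus $\Gamma_{e_0}^{-1/2}$.

On $\partial\mathcal D$, equations (\ref{control}) and (\ref{final}) give $\|b\|_\infty\le C\Theta+o(1)$. By (\ref{norm}), $\Theta\ge c$, so $\|b_h\|_\infty\le C$ there.

At $h=h_0$, multiply (\ref{final}) by $l$. The left side vanishes, so $\Theta=o(1)$ and $\|b_{h_0}\|_\infty\to\infty$. This contradicts the maximum modulus principle. Hence $\mathcal D$ contains an eigenvalue for all small $\eta$ in the subsequence, and (\ref{h0}) proves (\ref{lower}). \qed

\section{Slow dynamos in negative curvature and on the flat torus}

It remains to check the helicity condition.

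\begin{corollary}
Let $\Sigma$ have negative curvature, or more generally genus at least one. For an open dense set of pairs $(\psi,w)\in C^\infty(\Sigma)^2$, the flow $v$ is a dynamo for all sufficiently large $R$, and
\begin{equation}\label{law}
\gamma(\eta)=\lambda\,\frac{\ln\ln R+O(\ln\ln\ln R)}{\ln R}.
\end{equation}
\end{corollary}

\begin{proof}
The Euler characteristic is at most zero, so every Morse function has saddles. Consider Morse functions with distinct critical values and exactly one saddle $s$ of largest exponent. They form an open dense set. For these, both separatrices leaving $s$ return to $s$. So $M(0)$ is a number, continuous in $(\psi,w)$ and linear in $w$.

Let $\chi\ge0$ be a small bump function at a point of one loop. Adding $(\psi-\psi(s))\chi$ to $w$ raises the helicity of that loop by $\int\chi|u|^2dt>0$, and leaves the other unchanged. Hence the condition $M(0)\ne0$ is open and dense, and the Theorem applies.
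\end{proof}

\begin{corollary}
For the Roberts flow $\psi=\sin x_1\sin x_2$, $w=w_0\psi$ on the flat torus of period $2\pi$, with a constant $w_0\ne0$, formula (\ref{law}) holds with $\lambda=1$.
\end{corollary}

\begin{proof}
All four saddles have $\lambda_s=1$ and $w=0$. At each of them, $\sin x_1$ and $\sin x_2$, in some order, are coordinates as in (\ref{morse}). Every separatrix has $\ve_e^+\ve_e^-=1$, $z_e=0$, $\Gamma_e=2$ and $H_e=2w_0$. Two separatrices run along each arrow of
\[
(0,0)\to(\pi,0)\to(\pi,\pi)\to(0,\pi)\to(0,0).
\]
Thus $M(k)$ is $2\sqrt2\,w_0$ times a permutation matrix, and is not nilpotent.
\end{proof}

\section{Conclusions}

Over a closed surface of negative curvature, a generic steady flow with a stream function and an axial component amplifies magnetic field at every sufficiently small diffusivity. Its growth rate tends to zero, as the slow-dynamo claim of \cite{GA} suggests, but only at the logarithmic rate (\ref{law}). No force-free ansatz is made, and all terms of (\ref{ind}) are kept. Negative curvature forces saddles to exist, while the Ricci term does not affect the leading rate.

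The helicity condition cannot simply be dropped, since for constant $w$ the flow is planar in a moving frame. The results concern the nonrelativistic equation on the static space $\Sigma\times S^1$. They do not cover the Lorentzian $(1+1)$-dimensional model in \cite{GA}, multivalued stream functions, or degenerate critical points.

\end{document}
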